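# Generic spacetimes solve the semiclassical Einstein equation near a Cauchy surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a free scalar field with any mass and any curvature coupling $\xi\neq1/6$ on a smooth four-dimensional spacetime with a closed Cauchy surface $\Sigma$. We show that every smooth conserved symmetric tensor is, near $\Sigma$, the renormalized stress tensor of a Hadamard state, provided it satisfies one strict energy inequality for each causal Killing datum on $\Sigma$. Generically there are no such data. Consequently an open dense set of metric initial data extends to exact smooth solutions of the semiclassical Einstein equation with positive Hadamard states. This answers the existence question of Juárez-Aubry, Kay, Miramontes and Sudarsky for the semiclassical constraints.

## 1. Introduction

The semiclassical Einstein equation is
$$\mathrm{Ric}-\tfrac12Rg+\Lambda g=\kappa\langle T\rangle_\omega,\qquad\kappa>0.\tag{SCE}$$
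Here $\omega$ is a Hadamard state of the real scalar field with operator $P=-\Box+\mu$, where $\mu=m^2+\xi R$. We fix any conserved, locally covariant renormalization of $T$ [Mo].

The equation is of fourth order. Its metric data are a quadruple $(h,\dot h,\ddot h,h^{(3)})$, consisting of the induced metric and three Gaussian time derivatives. The initial state must be positive and must satisfy an infinite tower of constraints, which come from (SCE) and the Hadamard condition.

Juárez-Aubry, Kay, Miramontes and Sudarsky [JKMS, §1] call such states *surface Hadamard*. They pose the open question of exhibiting quadruples for which these states exist, and of finding how many there are. They expect that for many quadruples there are none. The survey [J2] lists the construction of such data among the basic difficulties of the theory.

### Previous results

- Solutions with positive states have been constructed in symmetric settings: cosmological spacetimes [PS, GS, MPS], static spacetimes [Sa, J3], and conformally static spacetimes with conformal coupling [JM]. Around Minkowski space the linearized problem is solved in [GMMPS].
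- The strongest result without symmetry that I know is Juárez-Aubry's [J1]. It requires $\xi=1/2$, analytic data, and a metric solving the vacuum equations of quadratic gravity. It does not establish positivity of the two-point function. Both positivity and the smooth case are left open there.

### New results

Let $\Sigma$ be a closed connected 3-manifold and $I\ni0$ an open interval. Let
$$M=I\times\Sigma,\qquad g=-dt^2+h_t,$$
with $h_t$ smooth. Every spacetime has this form near a closed spacelike Cauchy surface. We identify $\Sigma$ with $\{t=0\}$, write $h,\dot h,\ddot h$ for values at $t=0$, and write $D$ for the spatial connection.

Following [BC], a *Killing datum* is a pair $X=(N,\beta)$, a function and a vector field on $\Sigma$, such that
$$N\dot h+\mathcal L_\beta h=0,\qquad N\ddot h+\mathcal L_\beta\dot h+2D^2N=0.\tag{1}$$
It is *causal* if $N\ge|\beta|$. Put
$$E_X(\tau)=\int_\Sigma(N\tau_{00}+\beta^i\tau_{0i})\,d\mathrm{vol}_h,\qquad e(X)=\inf_\omega E_X(\langle T\rangle_\omega)\in[-\infty,\infty),$$
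where the infimum is over Hadamard states.

**Theorem 1.** *Let $m\ge0$ and $\xi\ne1/6$. Let $\tau$ be a smooth conserved symmetric tensor on $M$ such that*
$$E_X(\tau)>e(X)\quad\text{for every nonzero causal Killing datum }X.\tag{2}$$
*Then there is a quasifree Hadamard state $\omega$ on $M$ with $\langle T\rangle_\omega=\tau$ in a neighbourhood of $\Sigma$.*

The non-strict form of (2) is obviously necessary.

**Corollary 2.** *The triples $(h,\dot h,\ddot h)$ with no nonzero causal Killing datum form an open dense set in the $C^\infty$ topology. This set contains all triples with $\operatorname{tr}_h\dot h\ge0$ and $\operatorname{tr}_h\dot h\not\equiv0$.*

*If $\xi\neq 1/6$, every smooth metric inducing such a triple solves (SCE) near $\Sigma$, for an infinite-dimensional convex set of Hadamard two-point functions.*

In particular $h^{(3)}$ is arbitrary. The Cauchy data of these solutions satisfy the whole tower of constraints, so the quadruples that admit no such state form a nowhere dense set.

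**Corollary 3.** *Let $\xi\ne1/6$. In any smooth spacetime, let $S$ be a compact proper subset of a connected spacelike hypersurface. Every smooth conserved symmetric tensor defined near $S$ is the stress tensor of a Hadamard state on some globally hyperbolic neighbourhood of $S$. In particular, every smooth Lorentzian 4-metric locally solves (SCE).*

Taking $\tau=0$ gives positive versions, local to $S$, of the "quantum stealth" two-point functions of [J1].

**Scope.** These are existence theorems. I do not prove uniqueness or well-posedness for a prescribed initial state. The neighbourhood depends on $\tau$, as quantum energy inequalities require. Neither hypothesis of Theorem 1 can simply be dropped:

- For $m=0$ and $\xi=1/6$, the trace of $\langle T\rangle_\omega$ is independent of $\omega$.
- On an ultrastatic spacetime with $\xi=0$ and $m>0$, the number $e(1,0)$ is the finite ground state energy.

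### Method

Gottschalk and Siemssen [GS] treat the coincidence limits of the regular part of a cosmological two-point function as an infinite linear dynamical system. Its generator contains a shift, and positivity is dealt with separately.

We read this system as a control system with the stress tensor as output. The shift makes every time derivative of the output freely prescribable, with or without symmetry (§3). A parametrix upgrades this from jets to neighbourhoods (§4). We then find all obstructions to positivity (§5) and restore positivity exactly (§6).

## 2. Preliminaries

### Bisolutions

We identify a quasifree state with its two-point function. Inequalities between kernels are meant in the sense of positive type. Hadamard states exist, and any two differ by a smooth kernel [FNW, Ra].

Let $\mathcal W$ be the Fréchet space of smooth real symmetric bisolutions of $P$ on $M\times M$. If $\omega$ is Hadamard, $W\in\mathcal W$ and $\omega+W\ge0$, then $\omega+W$ is Hadamard and
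$$\langle T\rangle_{\omega+W}=\langle T\rangle_\omega+T[W].$$
Here, with brackets on the right denoting coincidence limits,
$$w=[W],\qquad Z_{ab}=[\nabla_{(a}\nabla'_{b)}W],\qquad Y=Z-\tfrac12g(\operatorname{tr}Z+\mu w),$$
$$T[W]=Y+\xi(g\Box-\nabla\nabla+\mathrm{Ric})w.\tag{3}$$
These formulas also apply to complex, nonsymmetric bisolutions, and they depend only on the symmetric part. The field equation gives
$$\mathcal C(Y,w):=\big(\operatorname{div}Y+\tfrac12w\,d\mu,\ \Box w+2\operatorname{tr}Y+2\mu w\big)=0.\tag{4}$$

### Conserved tensors

Let $M_b=[-b,b]\times\Sigma$. Let $\mathcal T_b$ be the Fréchet space of smooth conserved symmetric tensors on $M_b$. With $\theta=\frac12\operatorname{tr}\partial_th_t$, conservation reads
$$(\partial_t+\theta)\tau_{0i}=D^j\tau_{ij},\qquad(\partial_t+\theta)\tau_{00}=D^i\tau_{0i}-\tfrac12\tau^{ij}\partial_th_{ij}.\tag{5}$$
Thus $\mathcal T_b$ is freely parametrized by $\tau_{ij}$ on $M_b$ and $\tau_{0a}$ on $\Sigma$. Define the jet
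$$j\tau=\big(\tau_{0a}|_\Sigma,\ (\partial_t^n\tau_{ij}|_\Sigma)_{n\ge0}\big),$$
with the product $C^\infty$ topology. We will use the following fact.

**(J)** *Given a neighbourhood $\mathcal N$ of $0$ in $\mathcal T_b$, every $\tau$ with $j\tau$ sufficiently small agrees near $\Sigma$ with an element of $\mathcal N$.*

To see this, write $\tau_{ij}$ as its Taylor polynomial of degree $k$ in $t$ plus a remainder. Multiply the remainder by a cutoff $\chi(t/\delta)$ equal to one near $t=0$. The product tends to zero in $C^k$ as $\delta\to0$. Then integrate (5).

### Killing data

**Lemma 4.** *Distributional solutions of (1) are smooth and form a finite-dimensional space. A nonzero causal Killing datum has $N>0$ everywhere.*

*Proof.* The usual Killing identity expresses $D^2\beta$ linearly in $D(\mathcal L_\beta h)$ and $\beta$. Hence (1) makes $(N,DN,\beta,D\beta)$ parallel for a smooth linear connection. This proves the first claim. If $N\ge|\beta|$ and $N(x)=0$, then $DN$, $\beta$ and $D\beta$ also vanish at $x$. So $X=0$. ∎

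Call $X$ *normalized* if $(N,DN,\beta,D\beta)$ has norm one at a fixed point. The normalized causal Killing data form a compact set.

### Green functions

Let $G^\pm$ be the retarded and advanced Green functions, and put $G=G^+-G^-$. If $\chi(t)$ rises from $0$ to $1$, every solution satisfies $u=G[P,\chi]u$.

Fix $a>0$ so small that the causal cone in $M_{4a}$ of each point of $M_{4a}$ lies in a causal, convex normal neighbourhood. On $M_{4a}\times M_{4a}$ we then have the Hadamard form [Fr, Ch. 4; BGP, Ch. 2]
$$G^\pm(p,q)=U(p,q)\,\delta_\pm(\sigma)+V^\pm(p,q)\,\mathbf 1_{p\in J^\pm(q)}.\tag{6}$$
Here $\sigma$ is the world function, $U$ and $V^\pm$ are restrictions of smooth functions, and $U$ is a nonzero constant up to terms of second order at the diagonal.

The wave front set of $G$ consists of pairs of nonzero null covectors. Therefore
$$u_{F,z}(p)=\int G(p;s,z)F(s)\,ds\tag{7}$$
is smooth in $(p,z)\in M\times\Sigma$ and depends continuously on $F\in C_c^\infty(I)$.

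## 3. The moment hierarchy

For a spatial covector $k$ put
$$\Pi_{ij}(k)=k_ik_j-(1-4\xi)|k|_h^2h_{ij}.$$
These tensors span all symmetric 2-tensors. Indeed, if $f^{ij}\Pi_{ij}(k)=0$ for all $k$, then $f=(1-4\xi)(\operatorname{tr}f)h^{-1}$. Taking the trace gives $(6\xi-1)\operatorname{tr}f=0$, so $f=0$.

**Lemma 5.** *Any finitely many entries of $jT[W]$ can be prescribed arbitrarily by a choice of $W\in\mathcal W$.*

*Proof.* Consider the equal-time functions
$$(A,B,C,H)=\big(W,\ \tfrac12(\partial_t+\partial_{t'})W,\ \partial_t\partial_{t'}W,\ \tfrac12(\partial_t-\partial_{t'})W\big)\big|_{t'=t}.$$
Write the two spatial points as $\exp_z(\pm r/2)$, using the metric $h$. At $t=0$ these four functions are free Cauchy data, except that $A,B,C$ are even in $r$ and $H$ is odd.

The *moments* are their Taylor coefficients at $r=0$. They are tensor fields in $z$. A coefficient of degree $l$ is given weight $l$ in $A$, weight $l+1$ in $B$ or $H$, and weight $l+2$ in $C$.

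By the field equation, the time derivative of a moment of weight $n$ is a sum of two terms. One is a pointwise linear function of moments of weight $n+1$. The other is a differential expression in $z$ in moments of weight at most $n$. At $t=0$ the first term is that of the flat homogeneous system
$$\partial_tA=2B,\qquad\partial_tB=\Delta_rA+C,\qquad\partial_tC=2\Delta_rB,\qquad\partial_tH=0.$$
The first three equations are the shift part of the hierarchy in [GS].

By (3) and induction,
$$\partial_t^nT[W]|_\Sigma=\Phi_n(\text{moments of weight }n+2)+(\text{differential expression in lower weights}).$$
Here $\Phi_n$ is the pointwise linear map of the flat, massless, spatially homogeneous problem. In that problem there are no lower-weight terms.

The flat bisolution $\cos(k\cdot r)\cos(|k|(t+t')+\vartheta)$ has
$$T_{0a}=0,\qquad T_{ij}=\Pi_{ij}(k)\cos(2|k|t+\vartheta).$$
The flat bisolution $\cos(k\cdot r-|k|(t-t'))$ has $T_{0a}=|k|(|k|,-k)$. Hence $\Phi_0$ is onto all ten components, and the spatial part of every $\Phi_n$ is onto.

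Surjective bundle maps have smooth right inverses. We can therefore choose the moments successively by weight. Finitely many moments are realized by Cauchy data that are polynomial in $r$ near $r=0$. ∎

## 4. Prescribing the stress tensor without positivity

**Proposition 6.** *For some $b\in(0,a]$, the map $T:\mathcal W\to\mathcal T_b$ is onto.*

Write $\mathbf JW=(Y,w)|_{M_a}$. For integers $s\geq 0$ we use the norms
$$\|u\|_s=\sum_{j\le s}\sup_t\|\partial_t^ju(t)\|_{H^{s-j}(\Sigma)},\qquad|(Y,w)|_s=\|Y\|_s+\|w\|_{s+1}.$$
A *source* is a smooth symmetric tensor $f$ supported in $M_{3a}$. The energy estimate gives $\|G^\pm\varphi\|_{s+1}\le C_s\|\varphi\|_s$ on $M_a$ for $\varphi$ supported in $M_{3a}$.

The symbol $O_n$ denotes a linear differential operator of order at most $n$. For a one-form $\gamma$ put
$$(\mathcal S_\nu\gamma)_{ab}=\nabla_a\gamma_b+\nabla_b\gamma_a-\nu g_{ab}\operatorname{div}\gamma .$$

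### 4.1 Sources split in time

**Lemma 7.** *There are linear maps $W_\varepsilon$, $0<\varepsilon\le\varepsilon_0$, from sources to $\mathcal W$, a differential operator $\mathbf L=(L,L')$, a linear operator $\mathcal V$, and an integer $d$, with the following properties for all $s$.*

(a) *Each continuous seminorm of $W_\varepsilon f$ is at most $C\varepsilon^{-j}\|f\|_j$ for some $C,j$.*

(b) $|\mathbf JW_\varepsilon f-\mathbf Lf-\mathcal Vf|_s\le C_s\varepsilon\|f\|_{s+d}$.

(c) $|\mathcal Vf|_s\le C_s\|f\|_{s+1}$.

(d) *$L'$ has order at most two, and for a third-order operator $\mathcal X$,*
$$L(F-\tfrac15g\operatorname{tr}F)=\Box^2F+\mathcal S_3\mathcal XF+O_2(F).$$

(e) *$\mathcal C\mathbf L$ has order at most one.*

*Proof.* For $q=(s,z)$ put $q_\pm=(s\pm\lambda,z)$. Identify tensors at $q_\pm$ and $q$ by parallel transport along the vertical geodesic. Choose a real $\rho\in C_c^\infty(1,2)$ with
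$$\int\rho=1,\qquad\int\rho(\lambda)\lambda^{-j}d\lambda=0\quad(1\le j\le4).$$
Let $W_\varepsilon f$ be the symmetric part of
$$\int\frac{d\lambda}{\varepsilon}\rho\Big(\frac\lambda\varepsilon\Big)\int f^{cd}(q)\,\nabla_cG(p,q_+)\nabla_dG(p',q_-)\,d\mathrm{vol}(q),$$
where the derivatives act on the second arguments. Using $s\pm\lambda$ as independent variables, (7) gives smoothness and (a).

In $\mathbf JW_\varepsilon f$ each factor receives at most one further derivative, in $p$. Since $q_+$ is in the chronological future of $q_-$, formula (6) gives
$$G(p,q_+)G(p,q_-)=G^+(p,q_+)V^+(p,q_-)+V^-(p,q_+)G^-(p,q_-)-G^-(p,q_+)G^+(p,q_-).\tag{8}$$
The same identity holds with derivatives on the factors. The last product is well defined: the two cones meet transversally, and each factor is smooth at the other's vertex.

Let $\mathcal V_\lambda f$ be the contribution of the first two terms, and $\mathcal D_\lambda f$ that of the last.

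*The first two terms.* After a time translation of $f$, the kernel of $\mathcal V_\lambda$ is a sum of derivatives of $G^\pm(p,q)$ multiplied by functions smooth in $(p,q,\lambda)$, including at $\lambda=0$. There are at most two derivatives in the $Y$-component and at most one in the $w$-component.

A smooth multiplier is a rapidly convergent sum of products of a function of $p$ and a function of $q$. The energy estimate therefore gives (c) for $\mathcal V:=\mathcal V_0$. It also gives
$$|(\mathcal V_\lambda-\mathcal V)f|_s\le C_s\lambda\|f\|_{s+2}.\tag{9}$$

*The last term.* It is supported in $J^+(q_-)\cap J^-(q_+)$. Take a local orthonormal frame with $e_0=\partial_t$, and put $p=\exp_q(\lambda y)$. The points $q_\pm$ are then $y=\pm e_0$.

The rescaled metric $\lambda^{-2}g$, radial parallel transport, $\lambda^{-2}\sigma$, $U$, $\lambda^2V^\pm$ and $\lambda^2\mu$ are all smooth in $\lambda$ at $0$. Each differs from its flat massless value by $O(\lambda^2)$. So the $Y$-component, paired with a test tensor $\psi$, is
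$$\lambda^{-4}\int f(q)\cdot\big\langle\Delta(\lambda,q;y),\psi(\exp_q\lambda y)\big\rangle\,d\mathrm{vol}(q),\qquad\Delta=\Delta_0+O(\lambda^2).\tag{10}$$
Here $\psi$ is expressed in the radially parallel frame, $\Delta$ is a smooth family of compactly supported distributions in $y$, and $\Delta_0$ is the flat one. The $w$-component has the same form with $\lambda^{-2}$ in place of $\lambda^{-4}$.

Locally in $y$, the family $\Delta$ is a finite sum of smooth multiples of fixed distributions, pulled back by diffeomorphisms depending smoothly on $(\lambda,q)$. To see this, use normal coordinates at a vertex, and use the two world functions as coordinates where the cones meet. Consequently each parameter derivative raises the order of the distribution by at most one.

Solving $p=\exp_q(\lambda y)$ for $q$ and using Sobolev embedding, we obtain
$$|\partial_\lambda^5(\lambda^4\mathcal D_\lambda f)|_s\le C_s\|f\|_{s+d}$$
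for small $\lambda\ge0$, with $d\ge2$ independent of $s$.

By (10), the Taylor coefficients of $\lambda^4\mathcal D_\lambda$ are differential operators. Let $\mathbf L$ be the coefficient of $\lambda^4$. The moment conditions on $\rho$ remove the lower coefficients. Together with (9), this proves (b).

*Proof of (d).* The $w$-version of (10) shows that $L'$ has order at most two. Since $\Delta$ has no term linear in $\lambda$, the transpose of $L$ is the flat fourth-order operator, written with symmetrized covariant derivatives, plus $O_2$. It remains to compute the flat symbol. It is a polynomial, so we may compute it at timelike $\zeta$.

In the flat massless case $V^\pm=0$ and $\hat G(k)$ is a multiple of $\operatorname{sgn}(k_0)\delta(k^2)$. For timelike $\zeta$, the null pairs with $k+k'=\zeta$ have equal time orientation. They are $\zeta/2\pm l$, where $l\perp\zeta$ and $l^2=-\zeta^2/4$.

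The measure $\delta(k^2)\delta(k'^2)d^4k$ is uniform on this sphere, and its total mass is independent of $\zeta$. So the limit as $\varepsilon\to0$ of the symbol of $f\mapsto Z$ is a nonzero constant times the spherical mean $\langle k_{(a}k'_{b)}f(k,k')\rangle$.

Put $S=\zeta^2g-\zeta\zeta$. Then
$$\langle l_al_b\rangle=-\tfrac1{12}S_{ab},\qquad\langle l_al_bl_cl_d\rangle=\tfrac1{240}(S_{ab}S_{cd}+S_{ac}S_{bd}+S_{ad}S_{bc}).$$
Thus $240$ times the mean equals
$$15(\zeta f\zeta)\zeta\zeta+5(S\cdot f)\zeta\zeta+5(\zeta f\zeta)S+(S\cdot f)S+2SfS.$$
Substitute $f=F-\frac15g\operatorname{tr}F$ and pass from $Z$ to $Y=Z-\frac12g\operatorname{tr}Z$. The result is twice
$$(\zeta^2)^2F+\zeta\gamma+\gamma\zeta-3(\zeta\cdot\gamma)g,\qquad\gamma=2(\zeta F\zeta)\zeta-\zeta^2F\zeta .$$
The coefficients are built from $g$, so they are parallel. Reordering four covariant derivatives produces only $O_2$ terms. After multiplying $W_\varepsilon$ by a constant, this proves (d).

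*Proof of (e).* By (4) and (b), $\mathcal C\mathbf L=-\mathcal C\mathcal V$. The kernel on the right is a sum of smooth multiples of derivatives of $G^\pm$ of order at most three.

Let $f=e^{i\nu\phi}f_0$, with $d\phi$ timelike on $\operatorname{supp}f_0$. The operator $P$ is elliptic in this direction. The usual asymptotic construction therefore gives, for amplitudes $c$ with this support,
$$G^\pm(e^{i\nu\phi}c)=\nu^{-2}e^{i\nu\phi}c_\nu+O(\nu^{-\infty}),$$
with $c_\nu$ bounded in $C^\infty$. Hence $\mathcal C\mathbf Lf=O(\nu)$. A principal symbol of order two or more would thus vanish on all timelike covectors, and so vanish identically. ∎

### 4.2 Inverting the local part

Let $\mathcal Y$ be the space of smooth solutions $(Y,w)$ of (4) on $M_a$. The next argument is a gauge-fixing argument of the kind used in quadratic gravity [No].

**Lemma 8.** *Let $(Y,w)\in\mathcal Y$ satisfy $Y_{0a}=w=\partial_tw=0$ on $\Sigma$. There is a source $f$, supported in $M_{2a}$ and depending linearly on $(Y,w)$, such that for all $s$*
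$$\|f\|_{s+2}+|\mathbf Lf-(Y,w)|_{s+1}\le C_s\|Y\|_s.$$

*Proof.* Put $f=F-\frac15g\operatorname{tr}F$. On $M_a$, solve for $F$, a one-form $\gamma$ and a function $v$:
$$Lf-\mathcal S_3\mathcal XF-\mathcal S_1\gamma=Y,\qquad\mathcal C(\mathcal S_1\gamma,v)=\mathcal C\mathbf Lf.\tag{11}$$
Impose zero Cauchy data on $\Sigma$: four for $F$, and two each for $\gamma$ and $v$.

We have $\operatorname{div}\mathcal S_1\gamma=\Box\gamma+\mathrm{Ric}\,\gamma$. By Lemma 7(d,e), the system has the form
$$\Box^2F=Y+O_2(F)+O_1(\gamma),\qquad\Box(\gamma,v)=O_1(F,\gamma,v).$$
Each inversion of $\Box$ with zero data gains one derivative and one time integration in the energy estimate. Picard iteration therefore gives a unique smooth solution, with
$$\|F\|_{s+2}+\|\gamma\|_{s+2}+\|v\|_{s+2}\le C_s\|Y\|_s.$$

Set $\gamma'=\mathcal XF$ and $v'=L'f-v-w$. By (11), $\mathcal C(\mathcal S_3\gamma',v')=0$. That is,
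$$\Box\gamma'-2\nabla\operatorname{div}\gamma'=O_0(\gamma',v'),\qquad\Box v'=O_1(\gamma',v').\tag{12}$$
The divergence of the first equation gives $\Box\operatorname{div}\gamma'=O_1(\gamma',v')$. So $(\gamma',\operatorname{div}\gamma',v')$ solves a homogeneous system of wave equations. We check that its Cauchy data vanish.

All derivatives of $F$ of order at most three vanish on $\Sigma$. Hence $\gamma'$, $v'$ and $\partial_tv'$ vanish there. By Lemma 7(e), the fourth-order symbol of $L$ at $dt$ has zero contraction with $dt$, so $(Lf)_{0a}=0$ on $\Sigma$.

Equation (11) now gives $(\mathcal S_3\gamma')_{0a}=0$ on $\Sigma$. These components are $-\partial_t\gamma'_0$ and $\partial_t\gamma'_i$, so $\partial_t\gamma'=0$ there. Then (12) gives $\partial_t^2\gamma'=0$ on $\Sigma$. All Cauchy data therefore vanish, and $\gamma'=0$, $v'=0$.

We conclude that $\mathbf Lf=(Y,w)+(\mathcal S_1\gamma,v)$, which gives the estimate. Finally, extend $f$ in $t$ by Seeley's extension operator, which is bounded in all these norms. ∎

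### 4.3 Proof of Proposition 6

Let $x=(Y,w)\in\mathcal Y$.

*Removing the data on $\Sigma$.* For a fixed smooth solution $v$ and any solution $u$ we have $|\mathbf J(u\otimes v)|_s\le C\|u\|_{s+1}$. The choice of Cauchy data $(1,0)$ for $v$ and $(w|_\Sigma,0)$ for $u$ reproduces $w|_\Sigma$.

If instead $u$ has data $(0,\psi)$, then on $\Sigma$ the pair $\mathbf J(u\otimes v)$ has
$$w=0,\qquad\partial_tw=\psi v,\qquad Y_{0a}=\tfrac12\psi\nabla_av.$$
Choose finitely many solutions $v$ whose 1-jets span at every point of $\Sigma$. We obtain a linear map $R_0:\mathcal Y\to\mathcal W$ with $|\mathbf JR_0x|_s\le C_s|x|_s$, such that Lemma 8 applies to $x-\mathbf JR_0x$. Let $f$ be the resulting source.

*A parametrix.* Take a Littlewood–Paley decomposition $f=\sum_{n\geq0} f_n$ into sources, using charts. It satisfies $\|f_n\|_{s'}\le C_{s,s'}2^{n(s'+1-s)}\|f\|_s$ for all $s,s'$. Put
$$Rx=R_0x+\sum_nW_{\varepsilon_n}f_n,\qquad\varepsilon_n=\varepsilon_02^{-n(d+1)}.$$
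Since $f$ is smooth, the series converges in $\mathcal W$ by Lemma 7(a). The errors in Lemma 7(b), measured in $|\cdot|_{s+1}$, sum to at most
$$C\sum_n\varepsilon_n\|f_n\|_{s+1+d}\le C\|f\|_{s+2}.$$
With Lemmas 7(c) and 8, this gives
$$\mathbf JR=1+\mathcal K,\qquad|\mathcal Kx|_{s+1}\le C_s|x|_s\quad\text{for all }s.$$

The operator $\mathcal K$ is compact on the completion of $\mathcal Y$ in $|\cdot|_0$. If $x$ lies in this completion and $(1+\mathcal K)x\in\mathcal Y$, then $x\in\mathcal Y$ by iteration. So $\mathbf J\mathcal W$ has finite codimension in $\mathcal Y$.

Formula (3) maps $\mathcal Y$ onto $\mathcal T_a$. Indeed, given $\tau$, solve
$$(3\xi-\tfrac12)\Box w-m^2w=\operatorname{tr}\tau$$
and define $Y$ by (3); then (4) holds. Hence $T\mathcal W$ has finite codimension in $\mathcal T_a$. The restrictions $\mathcal T_a\to\mathcal T_b$ are onto, so the same holds in each $\mathcal T_b$. By the open mapping theorem these ranges are closed.

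*Removing the cokernel.* Regard the annihilator of $T\mathcal W\subset\mathcal T_b$ as a subspace of the dual of $\mathcal T_a$. These finite-dimensional spaces decrease as $b\downarrow0$, so they stabilize at some $b>0$.

A functional in the stable space vanishes on every tensor that vanishes near $\Sigma$. In the parametrization given by (5), it is a distribution supported on $\Sigma$. It therefore depends on only finitely many entries of $j\tau$. By Lemma 5 it is zero. ∎

## 5. Functionals that are bounded below

Helfer [He] showed, using pair excitations, that Hamiltonians on a Cauchy surface are generically unbounded below. Ford, Helfer and Roman [FHR] found a logarithmic version of the effect in flat space. We use this mechanism to classify all semibounded functionals of the jet.

**Proposition 9.** *Let $\ell$ be a continuous linear functional of $j\tau$ such that $\ell(\langle T\rangle_\omega)$ is bounded below on Hadamard states. Then $\ell=E_X$ for a causal Killing datum $X$.*

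*Proof.* We can write
$$\ell(\tau)=E_X(\tau)+\sum_{n=0}^{n_0}\langle f_n^{ij},\partial_t^n\tau_{ij}|_\Sigma\rangle,$$
where $X=(N,\beta)$ and the $f_n$ are distributions.

Fix a chart of $\Sigma$ and a real test function $\psi$ in it. Geometrical optics [La] gives exact solutions $u_k$, for $k\in\mathbb Z^3\setminus\{0\}$, such that on a fixed thin slab
$$u_k=e^{i\phi_k}\alpha_k+O(|k|^{-\infty}),\qquad\phi_k|_\Sigma=k\cdot x,\quad\partial_t\phi_k=-|D\phi_k|_{h_t},\quad\alpha_k|_\Sigma=\psi.$$
The $\alpha_k$ are bounded in $C^\infty$ and supported in a fixed compact part of the chart. The remainder estimate holds in $C^\infty$, and the remainder has zero Cauchy data.

The tensor $T[\bar u_k\otimes u_k]$ is $O(|k|^2)$ in $C^\infty$. Put $q_k=\ell(T[u_k\otimes u_{-k}])$.

*Step 1: we show that*
$$\sum_k|q_k|^2|k|^{-3}<\infty.\tag{13}$$

Fix a Hadamard state $\omega$ and regard it as an integral operator. Then $\omega\ge0$, $\bar\omega\ge0$ and $\omega-\bar\omega=\pm iG$. Let $g_k=\mp i[P,\chi]u_k$, with $\chi$ rising inside the thin slab. Then $(\omega-\bar\omega)g_k=u_k$.

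The $g_k$ oscillate with positive frequency, so the microlocal spectrum condition gives $\bar\omega g_k=O(|k|^{-\infty})$ in $C^\infty$. Therefore $v_k:=\omega g_k=u_k+O(|k|^{-\infty})$.

In the $L^2$ product,
$$\langle g_k,\omega g_l\rangle=\langle g_k,u_l\rangle+\langle g_k,\bar\omega g_l\rangle.$$
The last term decreases rapidly in both $k$ and $l$, by the Cauchy–Schwarz inequality for $\bar\omega$. Up to a phase, the first term is the Klein–Gordon product of $u_k$ and $u_l$ on $\Sigma$. Integration by parts in $x$ gives
$$|\langle g_k,\omega g_l\rangle|\le C|k|^{1/2}|l|^{1/2}(1+|k-l|)^{-4}.$$
By Schur's test, the Gram matrix of the vectors $|k|^{-1/2}g_k$ for the form $\omega$ is bounded on $\ell^2$. Bessel's inequality then gives, for some $c>0$,
$$\omega\ge c\sum_k|k|^{-1}v_k\otimes\bar v_k.$$

For a finitely supported complex sequence with $z_k=z_{-k}$, define $W\in\mathcal W$ by
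$$W=c\sum_k|k|^{-1}\Big(\bar z_kv_k\otimes v_{-k}+z_k\bar v_{-k}\otimes\bar v_k+|z_k|^2(\bar v_{-k}\otimes v_{-k}+v_{-k}\otimes\bar v_{-k})\Big).$$
Then
$$\omega+W\ge c\sum_k|k|^{-1}(v_k+z_k\bar v_{-k})\otimes\overline{(v_k+z_k\bar v_{-k})}\ge0.$$
So $\ell(T[W])$ is bounded below, uniformly in $(z_k)$. On the other hand, with $\tilde q_k=\ell(T[v_k\otimes v_{-k}])=q_k+O(|k|^{-\infty})$,
$$\ell(T[W])\le2c\sum_k|k|^{-1}\big(\operatorname{Re}\bar z_k\tilde q_k+C|k|^2|z_k|^2\big).$$
Taking $z_k=-\tilde q_k/(2C|k|^2)$ on larger and larger balls proves (13).

Since the lattice is three-dimensional, (13) has the following consequence.

**(∗)** *Suppose $q_k=Q(k)+O(|k|^{n-1})$, where $Q$ is continuous off the origin and homogeneous of degree $n\ge0$. Then $Q=0$.*

*Step 2: the expansion of $q_k$.* Up to $O(|k|^{-\infty})$ we have $T[u_k\otimes u_{-k}]=e^{i\Phi}\Theta$, where $\Phi=\phi_k+\phi_{-k}$ and $\Theta=O(|k|^2)$ in $C^\infty$. On $\Sigma$,
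$$\Phi=0,\qquad\partial_t\Phi=-2|k|_h,\qquad\Theta_{ij}=\psi^2\Pi_{ij}(k)+O(|k|).$$

Extend $X$ in time by $\partial_tN=0$ and $\partial_t\beta=\operatorname{grad}_{h_t}N$. Set $\pi(t)=N\partial_th_t+\mathcal L_\beta h_t$. Then $\pi(0)$ and $\pi'(0)$ are the left sides of (1).

Let $E(t)$ be the energy of a conserved tensor $\tau$ on the slice at time $t$. By (5), $E'(t)=-\frac12\langle\pi(t),\tau(t)\rangle$. For a cutoff $\chi_0(t)$ supported in the thin slab and equal to one near $0$, this gives
$$E_X(\tau)=\int_0^\infty\big(\tfrac12\chi_0\langle\pi,\tau\rangle-\chi_0'E\big)\,dt.$$

Insert $\tau=T[u_k\otimes u_{-k}]$ and integrate by parts in $t$ repeatedly. Each step gains a factor $|k|^{-1}$. The distributions have fixed finite order in $x$, so the remainder is eventually smaller than any given power of $|k|$. The boundary terms do not oscillate, because $\Phi|_\Sigma=0$.

We find that $E_X$ contributes
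$$c_0\langle\pi(0),\psi^2|k|_h^{-1}\Pi(k)\rangle+O(1)\tag{14}$$
to $q_k$. If $\pi(0)=0$, it contributes
$$c_1\langle\pi'(0),\psi^2|k|_h^{-2}\Pi(k)\rangle+O(|k|^{-1}).\tag{15}$$
Both constants are nonzero. The distribution $f_n$ contributes
$$\langle f_n,(-2i|k|_h)^n\psi^2\Pi(k)\rangle+O(|k|^{n+1}).$$

Apply (∗) successively to $f_{n_0},\dots,f_0$, then to (14), then to (15). The degrees are $n_0+2,\dots,2,1,0$. The chart is arbitrary, the functions $\psi^2$ span all test functions in it, and the $\Pi(k)$ span pointwise. Hence all $f_n$ vanish and $\pi(0)=\pi'(0)=0$. By Lemma 4, $X$ is a smooth Killing datum.

*Step 3: causality.* Any positive multiple of $u_k\otimes\bar u_k+\bar u_k\otimes u_k$ can be added to $\omega$. Therefore $E_X(T[\bar u_k\otimes u_k])\ge0$. The leading term is
$$\int_\Sigma\psi^2|k|_h\big(N|k|_h-\beta^ik_i\big).$$
Lattice directions are dense and $\psi$ is arbitrary, so $N\ge|\beta|$. ∎

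## 6. Restoring positivity

The point of the next lemma is that a single seminorm of $W$ controls all derivatives of the stress tensor of a dominating kernel.

**Lemma 10.**

(i) *There are a continuous seminorm $\|\cdot\|_*$ on $\mathcal W$ and a compact set $\mathcal B\subset\mathcal T_a$ with the following property. If $\|W\|_*<\eta$, then some $K\in\mathcal W$ satisfies $K\ge\pm W$ and $T[K]\in\eta\mathcal B$.*

(ii) *For every bounded set $\mathcal Q\subset\mathcal W$, some $K_*\in\mathcal W$ satisfies $K_*\ge\pm W$ for all $W\in\mathcal Q$.*

*Proof.* Let $J=(-3a,-2a)$, and fix a smooth volume measure $dz$ on $\Sigma$. For real $F\in C_c^\infty(J)$ use (7) to define
$$K_F=\int_\Sigma u_{F,z}\otimes u_{F,z}\,dz\in\mathcal W.$$
We claim that for every $j$,
$$\|T[K_F]\|_{C^j(M_a)}\le C_j\|F\|_{C^2}^2.\tag{16}$$

For $p\in M_a$, let $\phi(p,z)$ be the time at which the vertical line through $z$ meets the past light cone of $p$. Only those $z$ with $\phi\ge-3a$ contribute. By (6),
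$$u_{F,z}(p)=\alpha(p,z)F(\phi)+\int_{s<\phi}V^+(p;s,z)F(s)\,ds.$$
Both $\alpha$ and $\phi$ are smooth on the shell $-3a\le\phi\le-2a$. On the core $\phi\ge-2a$, the first term is absent and the integral runs over all of $J$.

Thus $T[u_{F,z}\otimes u_{F,z}](p)$ is a quadratic expression, with smooth coefficients, in
$$F(\phi),\quad F'(\phi),\quad F''(\phi),\quad\int_{s<\phi}\nabla_p^iV^+(p;s,z)F(s)\,ds\quad(i\le2).$$

Let $z(p,\vartheta,\nu)$ be the spatial position, at time $\vartheta$, of the geodesic from $p$ with initial velocity $-e_0+\nu^ie_i$. This map parametrizes the shell by $\vartheta\in\bar J$, $|\nu|=1$. It parametrizes the core by $\vartheta=-2a$, $|\nu|\le1$. Both parametrizations are diffeomorphisms depending smoothly on $p$.

Make these substitutions in the integral over $z$. On the shell, $\phi$ becomes the integration variable $\vartheta$. The point $p$ now occurs only in smooth coefficients, and never in an argument of $F$ or a limit of integration. This proves (16).

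Now choose $\chi$ rising from $0$ to $1$ within a compact subinterval of $J$. Then $W=(G\otimes G)\Psi$, where $\Psi=([P,\chi]\otimes[P,\chi])W$. Absorb the volume densities into $\Psi$, so that the integration measure is $ds\,dz$.

Expand $\Psi$ in real Fourier series in its two time variables:
$$\Psi=\sum_{n,n'}F_n(s)F_{n'}(s')\Psi_{nn'}(z,z').$$
Here $F_n$ is a trigonometric basis function on $J$, multiplied by a fixed cutoff in $C_c^\infty(J)$ equal to one on $\operatorname{supp}\chi'$.

The numbers $\lambda_n=\sum_{n'}\|\Psi_{nn'}\|_{L^2(\Sigma\times\Sigma)}$ decrease rapidly, uniformly for $W$ in a bounded set. Each seminorm of $K_{F_n}$ grows at most polynomially in $n$. So $K=\sum_n\lambda_nK_{F_n}$ converges in $\mathcal W$.

For a test function $f$ put $b_n(z)=\int u_{F_n,z}f\,d\mathrm{vol}$. Then
$$|W(\bar f,f)|\le\sum_{n,n'}\|\Psi_{nn'}\|\,\|b_n\|\,\|b_{n'}\|\le\sum_n\lambda_n\|b_n\|^2=K(\bar f,f).$$

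For (i), take
$$\|W\|_*=\sum_n\lambda_n\|F_n\|^2_{C^2},\qquad\mathcal B=\{\tau\in\mathcal T_a:\|\tau\|_{C^j}\le C_j\text{ for all }j\}.$$
The set $\mathcal B$ is compact by the Arzelà–Ascoli theorem. For (ii), replace $\lambda_n$ by its supremum over $\mathcal Q$. ∎

### Proof of Theorem 1

Take $b$ from Proposition 6. A continuous linear surjection of Fréchet spaces is open, and every compact set in its target is contained in the image of a compact set. Choose a compact set $\mathcal Q\subset\mathcal W$ with $T[\mathcal Q]\supset\mathcal B|_{M_b}$. Let $K_*$ dominate $\mathcal Q$, as in Lemma 10(ii).

The function
$$X\mapsto E_X(\tau)-e(X)=\sup_\omega E_X(\tau-\langle T\rangle_\omega)$$
is lower semicontinuous. By (2), it has a positive lower bound on the compact set of normalized causal Killing data. Fix $\eta>0$ so small that $\tau'=\tau-\eta T[K_*]$ still satisfies (2).

The set of jets $j\langle T\rangle_\omega$ of Hadamard states is convex, and we claim that $j\tau'$ lies in its closure. Otherwise the Hahn–Banach theorem gives a functional $\ell$ with
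$$\ell(\tau')<\inf_\omega\ell(\langle T\rangle_\omega).$$
By Proposition 9, $\ell=E_X$ for a causal Killing datum $X$, which is necessarily nonzero. This contradicts (2) for $\tau'$.

The image under $T$ of $\{\|W\|_*<\eta\}$ is a neighbourhood of $0$ in $\mathcal T_b$. By (J), there are a Hadamard state $\omega_0$ and $W\in\mathcal W$ with
$$\|W\|_*<\eta,\qquad\langle T\rangle_{\omega_0}+T[W]=\tau'\quad\text{near }\Sigma.$$
Lemma 10(i) gives $K\ge-W$ with $T[K]=\eta T[W']$ on $M_b$ for some $W'\in\mathcal Q$. Define
$$\omega=\omega_0+(W+K)+\eta(K_*-W').$$
Both added terms are smooth symmetric bisolutions of positive type, so $\omega$ is a Hadamard state. Near $\Sigma$,
$$\langle T\rangle_\omega=\tau'+T[K]+\eta T[K_*]-\eta T[W']=\tau.\qquad∎$$

## 7. Proofs of the corollaries

### Proof of Corollary 2

*Openness.* Suppose a sequence of triples converges, and each triple has a normalized causal Killing datum. These data are parallel sections of the connections in Lemma 4, and those connections converge. A subsequence therefore converges to a normalized causal Killing datum of the limit triple.

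*Density.* Fix a triple. Let $\mathsf D:H^2\times H^1\to L^2\times L^2$ send $(N,\beta)$ to the left sides of (1). Korn's inequality gives
$$\|N\|_{H^2}+\|\beta\|_{H^1}\le C(\|\mathsf DX\|_{L^2}+\|X\|_{L^2}).$$
So $\mathsf D$ has closed range.

On the kernel of the first component of $\mathsf D$, the Killing identity bounds $\beta$ in $H^2$. On that kernel, the second component is therefore a compact perturbation of $X\mapsto2D^2N$. Hessians have infinite codimension among $L^2$ symmetric tensors, whereas a compact perturbation of a surjection has range of finite codimension. Hence the range of $\mathsf D$ does not contain $\{0\}\times L^2$.

It follows that some pair $(q_0,q_1)$ with $q_1\ne0$ is orthogonal to the range. By Lemma 4, $\int N|q_1|^2$ has a positive lower bound on the normalized causal Killing data. Choose a smooth tensor $A$ so close to $q_1$ in $L^2$ that $\int N\,q_1\cdot A>0$ for all of them.

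For $\varepsilon\neq0$, a Killing datum of $(h,\dot h,\ddot h+\varepsilon A)$ satisfies $\mathsf DX=(0,-\varepsilon NA)$. Hence it has $\int N\,q_1\cdot A=0$. If normalized causal ones existed along a sequence $\varepsilon\to0$, a limit of them would contradict the choice of $A$. This proves density.

*Expanding data.* Integrating the trace of the first equation in (1) gives $\int N\operatorname{tr}_h\dot h=0$. If $\operatorname{tr}_h\dot h\ge0$ and is not identically zero, Lemma 4 excludes nonzero causal Killing data.

*Solutions.* For the triples in question, condition (2) is vacuous. Put
$$\tau=\kappa^{-1}(\mathrm{Ric}-\tfrac12Rg+\Lambda g).$$
Choose a bounded, linearly independent sequence $W_j\in\mathcal W$ whose Cauchy data vanish in one fixed neighbourhood of the diagonal of $\Sigma\times\Sigma$. By finite propagation speed, all $T[W_j]$ vanish in one neighbourhood of $\Sigma$.

Let $K_*$ dominate the $W_j$. Apply Theorem 1 to $\tau-T[K_*]$ to obtain a state $\omega$. Then all the states $\omega+K_*+W_j$, and their convex combinations, solve (SCE) near $\Sigma$. ∎

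### Proof of Corollary 3

Enclose $S$ in the interior of a compact connected domain in the hypersurface with smooth nonempty boundary. Let $\Sigma$ be the double of this domain. Extend the Gaussian form of the metric from a neighbourhood of $S$ to $I\times\Sigma$. Extend $\tau$ to a conserved tensor by extending its free data in (5).

Choose a smooth function $\varrho\ge0$, not identically zero, supported away from $S$. Let $\tau^\varrho$ be the conserved tensor with $\tau^\varrho_{ij}=0$, $\tau^\varrho_{0i}=0$ and $\tau^\varrho_{00}|_\Sigma=\varrho$. It vanishes near $S$.

On the normalized causal Killing data, $E_X(\tau^\varrho)=\int N\varrho$ has a positive lower bound by Lemma 4, while $e(X)-E_X(\tau)$ is bounded above. So $\tau+c\tau^\varrho$ satisfies (2) for large $c$.

Apply Theorem 1. Restrict the state to the domain of dependence, within a thin slab, of a small open neighbourhood of $S$ in $\Sigma$. By local covariance, its stress tensor there is $\tau$. ∎
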